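\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Lie}{\mathscr{L}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Contact approximation of foliations in higher dimensions]{Contact approximation of foliations in higher dimensions: an approach through Jacobi curves}
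\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Eliashberg--Thurston approximation theorem to all higher dimensions. On a closed manifold of odd dimension at least five, a smooth co-oriented foliation of codimension one is a limit of contact structures if and only if its tangent bundle admits a complex structure. There are no exceptional foliations, and the convergence holds in the $C^1$ topology. We also prove that, in these dimensions, the isotopy class of any contact structure is $C^0$-dense in its homotopy class of hyperplane fields. It follows that the existence theorem of Borman, Eliashberg and Murphy is $C^0$-dense, and that no Milnor--Wood inequality restricts contact structures transverse to a flow. The main tool is a higher-dimensional version of the contact Jacobi curves of Agrachev, Baranzini, Bellini and Rizzi.
\end{abstract}

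\maketitle
\tableofcontents

\section{Introduction}

A co-oriented hyperplane field $\xi=\ker\omega$ on a manifold of dimension $2n+1$ is a \emph{contact structure} if $\omega\wedge(d\omega)^n$ never vanishes. On an oriented manifold it is called \emph{positive} if this volume form is positive. At the opposite extreme, $\xi$ is tangent to a \emph{foliation} if $\omega\wedge d\omega=0$.

In dimension three the two notions are linked by the theorem of Eliashberg and Thurston \cite{ET}. Every co-oriented $C^2$ foliation of a closed oriented $3$-manifold, other than the foliation of $\Sph^2\times\Sph^1$ by spheres, is a $C^0$-limit of positive contact structures. The regularity assumption was later weakened in \cite{Bowden,KR}. This theorem is one of the main sources of contact structures on $3$-manifolds, and it raises the following question: \emph{which codimension-one foliations in dimension at least five are limits of contact structures?} To our knowledge, approximations have been constructed only for special foliations, see Section~\ref{sec:compare}.

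There is an obvious necessary condition. A contact structure is a symplectic vector bundle, and nearby hyperplane fields are isomorphic, so the tangent bundle of the foliation must admit a complex structure. In this paper we show that there is no other obstruction.

\subsection{Approximation of foliations}

Our main result corresponds to Theorem~\ref{thm:fol}.

\begin{theoremintro}[Contact approximation of foliations]\label{thm:A}
Let $\mathcal F$ be a smooth co-oriented codimension-one foliation of a closed oriented manifold of dimension $2n+1\geq5$. The following are equivalent:
\begin{enumerate}[label=$(\roman*)$]
\item the vector bundle $T\mathcal F$ admits a complex structure inducing its orientation;
\item $T\mathcal F$ is a $C^0$-limit of positive contact structures;
\item $T\mathcal F$ is a $C^1$-limit of positive contact structures.
\end{enumerate}
\end{theoremintro}

Nothing is assumed on the holonomy or on the topology of the leaves. For instance, the product foliations of $\Sph^6\times\Sph^1$ and of $\mathbb{CP}^n\times\Sph^1$, $n\geq2$, are $C^1$-limits of contact structures. Thus the three-dimensional exception has no analogue.

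\subsection{Contact Jacobi curves}

Our tool comes from the work of Agrachev, Baranzini, Bellini and Rizzi on quantitative tightness \cite{ABBR}. From each point of a Reeb orbit in a contact $3$-manifold they issue a circle of horizontal geodesics, labelled by an angle $\theta$, and they pull back the contact form by the time-$r$ map. This gives a curve of one-forms $r\mapsto\omega_r$, whose projectivization they call the \emph{contact Jacobi curve}. They show that $\omega_r(\partial_\theta)$ starts as $r^2/2$, and they locate overtwisted disks where the curve first returns to its initial value.

We perform the same construction from all points of the manifold at once, and we use only the germ of the curve at $r=0$. Given two vector fields $A,B$ tangent to $\ker\omega$, let $\omega_r$ be the pull-back of $\omega$ by the map $(p,\theta)\mapsto e^{r(\cos\theta A+\sin\theta B)}(p)$. By Theorem~\ref{thm:jet},
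\begin{equation}\label{eq:jet-intro}
\omega_r=\omega+r\,a+\Big(\frac{r^2}{2}\,d\omega(A,B)+r^3\,b\Big)d\theta,
\end{equation}
where $a$ and $b$ are smooth and $a$ has no $d\theta$ component. Now substitute $\theta=x/r^2$, for a function $x$. As $r\to0$ the right hand side tends to $\omega+\frac12 d\omega(A,B)\,dx$. An arbitrarily short arc of the Jacobi curve thus produces a change of $\omega$ of prescribed size.

The resulting self-map of the manifold is a diffeomorphism as soon as $A$ and $B$ are tangent to the level sets of $x$. Where these level sets are transverse to $\ker\omega$, this is compatible with $d\omega(A,B)\neq0$ exactly when the dimension is at least five.

\subsection{Density theorems}

Iterating this operation, we can move a contact form along any path of non-vanishing one-forms. The next statement is the closed case of Theorem~\ref{thm:orbit}.

\begin{theoremintro}[Density of isotopy classes]\label{thm:B}
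Let $\omega$ be a contact form on a closed manifold of dimension at least five, and let $\beta$ be homotopic to $\omega$ through nowhere vanishing one-forms. Then there are diffeomorphisms $\psi_k$, isotopic to the identity, such that $\psi_k\to\id$ and $\psi_k^*\omega\to\beta$ uniformly.
\end{theoremintro}

The proof is elementary, and it applies to tight and overtwisted structures alike. Combined with the existence theorem of Borman, Eliashberg and Murphy \cite{BEM}, it gives a $C^0$-dense form of the latter. The method also controls the derivative in one transverse direction, and this is the source of the $C^1$ convergence in Theorem~\ref{thm:A}. The next statement is the closed case of Theorem~\ref{thm:dense}.

\begin{theoremintro}[Dense existence theorem]\label{thm:C}
Let $M$ be a closed manifold of dimension $2n+1\geq5$. Let $\beta$ be a one-form and $V$ a vector field with $\beta(V)=1$, and let $\sigma$ be a symplectic structure on the vector bundle $TM/V$. Then there are contact forms $\omega_k$ with $\omega_k(V)=1$ such that
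\[
\omega_k\to\beta\qquad\text{and}\qquad\Lie_V\omega_k\to\Lie_V\beta\qquad\text{uniformly}.
\]
Moreover, the symplectic structure $d\omega_k$ on $\ker\omega_k\cong TM/V$ is homotopic to $\sigma$.
\end{theoremintro}

The following consequences are proved in Section~\ref{sec:cor}.

\begin{corollaryintro}\label{cor:D}
Let $M$ be a closed manifold of dimension $2n+1\geq5$. All hyperplane fields are co-oriented.
\begin{enumerate}[label=$(\roman*)$]
\item A continuous hyperplane field is a $C^0$-limit of contact structures if and only if it admits a complex structure. It is a $C^0$-limit of contact structures isotopic to a given one, $\xi$, if and only if it is homotopic to $\xi$.
\item A nowhere vanishing vector field $V$ is transverse to some contact structure if and only if $TM/V$ admits a complex structure.
\item Let $\xi$ be a contact structure and let $\Sigma\subset M$ be a closed submanifold. Assume that the inclusion $T\Sigma\to TM|_\Sigma$ is homotopic, through injective bundle maps, to one whose image is nowhere contained in $\xi$. Then an arbitrarily $C^0$-small ambient isotopy makes $\Sigma$ transverse to $\xi$.
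\end{enumerate}
\end{corollaryintro}

\subsection{Comparison with the state of the art}\label{sec:compare}

Several constructions of contact structures near degenerate hyperplane fields are known in higher dimensions. Altschuler and Wu \cite{AW} deform \emph{conductive} confoliations into contact structures. These must already be contact somewhere, so foliations are excluded. The structures of Bourgeois \cite{Bourgeois} on $M\times\mathbb T^2$ can be taken close to $\xi\oplus T\mathbb T^2$, where $\xi$ is a contact structure on $M$. Mori \cite{Mori} constructed foliations of $\Sph^5$ which are limits of contact structures.

The results closest to Theorem~\ref{thm:A} are those of Bertelson and Meigniez \cite{BM} and of Gironella and Toussaint \cite{GT}. Also relying on \cite{BEM}, they construct large classes of foliations with leafwise conformal symplectic structures, and deform some of them linearly into contact structures. A linear deformation is stronger than a $C^1$ approximation, but it exists only for particular foliations. For example, a fibration $\ker dz$ of a closed manifold has no deformation $dz+\varepsilon\lambda$ which is contact to first order, since $d\lambda$ would be an exact symplectic form on a closed fibre. In Theorem~\ref{thm:A} the foliation is arbitrary and is given in advance.

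The theorem of \cite{BEM} produces a contact structure in each homotopy class of almost contact structures, with no control on the position of the hyperplanes. In dimension three such control is impossible. Apart from the exception $\Sph^2\times\Sph^1$, contact structures transverse to the fibres of a circle bundle obey a Milnor--Wood inequality \cite{Giroux}, those close to a taut foliation are tight \cite{ET}, and for most foliations all nearby positive contact structures are isotopic \cite{Vogel}. Corollary~\ref{cor:D} shows that this rigidity is special to dimension three. In particular, since \cite{BEM} provides overtwisted structures, every foliation satisfying the conditions of Theorem~\ref{thm:A}, taut or not, is a $C^0$-limit of overtwisted ones.

Cardona and Presas \cite{CP} proved a parametric $h$-principle for embeddings transverse to a contact structure, assuming either an overtwisted complement or an extra condition on the formal derivative. Item $(iii)$ of Corollary~\ref{cor:D} removes both assumptions from the existence statement, in dimension at least five.

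As for the method, writing a correction as a sum of primitive terms and adding each of them by a fast circular motion is the scheme of Nash \cite{Nash}. The fact that small fast loops in two vector fields generate their bracket is classical, see \cite{KJ}. Here there is no normal direction to move in, and the loops are arranged so as to define diffeomorphisms.

\begin{remark}[Scope]
We approximate the hyperplane field alone. We do not claim that the forms $d\omega_k$ tame a prescribed complex structure, so there is no conflict with the rigidity results for confoliations in \cite{CG,GY}, which involve additional symplectic data. We do not know whether Theorem~\ref{thm:A} holds in the $C^2$ topology.
\end{remark}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes the notation and states the two results that we use without proof. In Section~\ref{sec:jacobi} we study contact Jacobi curves and construct the basic diffeomorphisms. Theorems~\ref{thm:B} and~\ref{thm:C} and Corollary~\ref{cor:D} are proved in Section~\ref{sec:density}, and Theorem~\ref{thm:A} in Section~\ref{sec:fol}.

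\section{Preliminaries}\label{sec:prelim}

Manifolds, forms and homotopies are smooth unless otherwise stated. We denote by $N$ a manifold of dimension $2n+1$ without boundary, possibly non-compact or disconnected. It carries an auxiliary Riemannian metric, and $\|\cdot\|$ is the corresponding supremum norm. For a map $\psi:N\to N$ we set $\dist(\psi,\id):=\sup_p\dist(\psi(p),p)$. A homotopy has \emph{compact support} if it is constant outside a compact subset of $N$. Isotopies start at the identity.

\subsection{Almost contact structures}

The \emph{Levi form} of a nowhere vanishing one-form $\gamma$ is
\[
\Lev(\gamma):=d\gamma|_{\ker\gamma}.
\]
Thus $\gamma$ is contact if and only if $\Lev(\gamma)$ is non-degenerate, and $\Lev(f\gamma)=f\Lev(\gamma)$ for every positive function $f$. An \emph{almost contact structure} is a pair $(\gamma,\sigma)$, where $\gamma$ is a nowhere vanishing one-form and $\sigma$ is a symplectic structure on the vector bundle $\ker\gamma$. Recall that an oriented vector bundle has a symplectic structure inducing its orientation if and only if it has a complex structure inducing it.

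If $V$ is a vector field with $\gamma(V)>0$, we identify $\ker\gamma$ with the quotient $TN/V$ by the line field spanned by $V$. For symplectic structures on $TN/V$ we write $\sigma\simeq\sigma'$ if they are joined by a compactly supported homotopy of symplectic structures.

\begin{example}[Graphs]\label{ex:graph}
Let $\mu=\mu(y,t)$ be a family of one-forms in the variable $y$, depending on a real parameter $t$, and let $V=\partial_t$. We have $d(dt+\mu)=d_y\mu+dt\wedge\partial_t\mu$, and $dt=-\mu$ on $\ker(dt+\mu)$. Hence, as a two-form in $y$,
\begin{equation}\label{eq:graph}
\Lev(dt+\mu)=d_y\mu-\mu\wedge\partial_t\mu.
\end{equation}
\end{example}

The next lemma is used to keep track of homotopy classes.

\begin{lemma}\label{lem:track}
Let $(\gamma_t,\sigma_t)$ and $(\gamma'_t,\sigma'_t)$, $t\in[0,1]$, be compactly supported homotopies of almost contact structures which agree at $t=0$. Assume that, for all $t$, the form $\gamma'_t$ is at no point a negative multiple of $\gamma_t$. If $\gamma_1(V)>0$ and $\gamma_1'(V)>0$, then $\sigma_1\simeq\sigma_1'$ on $TN/V$.
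\end{lemma}

\begin{proof}
Let $W_t$ be the sum of the positive unit normals to $\ker\gamma_t$ and $\ker\gamma'_t$. Both forms are positive on $W_t$. Hence the projection along $W_t$ is an isomorphism $P_t:\ker\gamma_t\to\ker\gamma_t'$, equal to the identity wherever $\gamma_t=\gamma'_t$. Parallel transport in the variable $t$, for the connection given by orthogonal projection, yields isomorphisms $G_t:\ker\gamma_1\to\ker\gamma_t$. They equal the identity for $t=1$, and also outside a compact set.

The families $G_t^*\sigma_t$ and $G_t^*P_t^*\sigma'_t$ are compactly supported homotopies of symplectic structures on $\ker\gamma_1$, and they agree at $t=0$. So $\sigma_1$ is homotopic to $P_1^*\sigma'_1$ with compact support. Finally, projecting along $(1-s)W_1+sV$ deforms $P_1$, with compact support, into the projection along $V$.
\end{proof}

\subsection{Two $h$-principles}

The first result is the existence theorem of Borman, Eliashberg and Murphy, applied relative to the complement of a relatively compact open set.

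\begin{theorem}[{\cite[Thm.~1.1]{BEM}}]\label{thm:BEM}
Let $(\beta,\sigma)$ be an almost contact structure on $N$ such that $\sigma=\Lev(\beta)$ outside a compact set. Then there is a compactly supported homotopy of almost contact structures from $(\beta,\sigma)$ to $(\omega,\Lev(\omega))$, for some contact form $\omega$.
\end{theorem}

The second one is the holonomic approximation theorem, which we need only for $1$-jets.

\begin{theorem}[{\cite[Thm.~3.1.1]{EM}}]\label{thm:HAT}
Let $X$ be a vector bundle over a closed manifold $M$, let $F$ be a section of its $1$-jet bundle, and let $P\subset M$ be a polyhedron of positive codimension. For every $\delta>0$ there are a diffeomorphism $\varphi$ of $M$ with $\dist(\varphi,\id)<\delta$, and a section $\lambda$ of $X$ over a neighbourhood of $\varphi(P)$, whose $1$-jet is $\delta$-close to $F$ on that neighbourhood.
\end{theorem}

\section{Contact Jacobi curves and twisting}\label{sec:jacobi}

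\subsection{Contact Jacobi curves}

Let $\omega$ be a contact form on $N$. A vector field is \emph{horizontal} if it is tangent to $\ker\omega$. We write $e^{rZ}$ for the flow of a vector field $Z$. The following definition adapts the one in \cite[Sec.~5.2]{ABBR}, with the Reeb orbit replaced by the whole manifold and geodesics replaced by integral curves.

\begin{defi}\label{def:jacobi}
Let $A,B$ be compactly supported horizontal vector fields. For $\theta\in\Sph^1=\R/2\pi\Z$ let $Z_\theta:=\cos\theta\,A+\sin\theta\,B$, and define
\[
E:\R\times N\times\Sph^1\to N,\qquad E(r,p,\theta):=e^{rZ_\theta}(p).
\]
Let $\omega_r:=E(r,\cdot,\cdot)^*\omega$, a one-form on $N\times\Sph^1$. The \emph{contact Jacobi curve} of $(A,B)$ at $(p,\theta)$ is the projectivization of the curve $r\mapsto\omega_r|_{(p,\theta)}$.
\end{defi}

We work with the representative $\omega_r$. Its behaviour at $r=0$ is the same as in \cite[Lemma~A.1]{ABBR}, up to second order.

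\begin{theorem}\label{thm:jet}
There are a one-form $a_{r,\theta}$ and a function $b_{r,\theta}$ on $N$, depending smoothly on $(r,\theta)\in\R\times\Sph^1$ and vanishing outside $\supp A\cup\supp B$, such that
\begin{equation}\label{eq:jet}
\omega_r=\omega+r\,a_{r,\theta}+\Big(\frac{r^2}{2}\,d\omega(A,B)+r^3\,b_{r,\theta}\Big)d\theta.
\end{equation}
\end{theorem}

\begin{proof}
The vector $\partial_rE=Z_\theta\circ E$ is horizontal, so $E^*\omega$ has no $dr$ component. Therefore
\[
E^*\omega=(e^{rZ_\theta})^*\omega+j\,d\theta,\qquad j:=\omega(\partial_\theta E).
\]
Evaluating $d(E^*\omega)=E^*d\omega$ on the pair $(\partial_r,\partial_\theta)$ we find
\[
\partial_rj=d\omega(Z_\theta\circ E,\partial_\theta E).
\]
In local coordinates $E=p+rZ_\theta(p)+O(r^2)$ and $\partial_\theta E=r\,\partial_\theta Z_\theta(p)+O(r^2)$. Hence $j=0$ at $r=0$, and
\[
\partial_rj=r\,d\omega(Z_\theta,\partial_\theta Z_\theta)+O(r^2)=r\,d\omega(A,B)+O(r^2).
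\]
Taylor's formula in $r$ with integral remainder, applied to $j$ and to $(e^{rZ_\theta})^*\omega$, gives \eqref{eq:jet} with smooth $a$ and $b$. Outside $\supp A\cup\supp B$ we have $E(r,p,\theta)=p$, so both remainders vanish there.
\end{proof}

\begin{example}[Standard contact structure]
On $\R^5$ let $\omega=dz+\frac12\sum_{i=1}^2(x_idy_i-y_idx_i)$. The horizontal fields $A=\partial_{x_1}+\frac{y_1}{2}\partial_z$ and $B=\partial_{y_1}-\frac{x_1}{2}\partial_z$ are complete, so the construction still makes sense. It gives
\[
\omega_r=\omega+r(\cos\theta\,dy_1-\sin\theta\,dx_1)+\frac{r^2}{2}\,d\theta.
\]
Setting $\theta=2x_2/r^2$ in $E$ we obtain diffeomorphisms of $\R^5$ which converge locally uniformly to the identity as $r\to0$. The corresponding pull-backs of $\omega$ converge to $\omega+dx_2$.
\end{example}

\subsection{Twisting along the level sets of a function}

By a \emph{ball} we mean a relatively compact open subset of $N$ diffeomorphic to $\R^{2n+1}$.

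\begin{prop}\label{prop:twist}
Let $\omega$ be a contact form on $N$, with $n\geq2$. Let $U$ be a ball, let $x\in C^\infty(U)$ satisfy $dx\wedge\omega\neq0$ at every point of $U$, and let $h\in C_c^\infty(U)$. For every $\varepsilon>0$ there is an isotopy $\psi_s$, $s\in[0,1]$, compactly supported in $U$, such that for all $s$
\[
\dist(\psi_s,\id)<\varepsilon,\qquad\|R_s\|<\varepsilon,\qquad\text{where}\quad R_s:=\psi_s^*\omega-\omega-s^2h\,dx.
\]
Given a vector field $V$ with $Vx=0$ on $U$, one can also require $\|R_s\|+\|\Lie_VR_s\|<\varepsilon$.
\end{prop}

\begin{proof}
\textbf{1. Choice of $A$ and $B$.} On $U$, the bundle $H:=\ker\omega\cap\ker dx$ has corank one in the symplectic bundle $\ker\omega$. So $d\omega|_H$ has a one-dimensional kernel, and the quotient of $H$ by this kernel is a symplectic bundle of rank $2n-2\geq2$. Since $U$ is contractible, this symplectic bundle is trivial. Hence there are sections $A_0,B_0$ of $H$ with $d\omega(A_0,B_0)=2$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ on $\supp h$, and set $A:=hA_0$ and $B:=\chi B_0$. Then
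\[
Ax=Bx=0,\qquad d\omega(A,B)=2h.
\]

\textbf{2. The isotopy.} Let $E$ be the map of Definition~\ref{def:jacobi}. For $r\in(0,1]$ define
\[
\psi_s(p):=E\big(sr,\,p,\,x(p)/r^2\big),\qquad p\in U.
\]
This map is the identity outside $\supp A\cup\supp B$, and we extend it to $N$ by the identity. Clearly $\psi_0=\id$.

The flows of the fields $Z_\theta$ preserve $U$ and $x$, so $x\circ\psi_s=x$. On the hypersurface $\{x=c\}$ the map $\psi_s$ coincides with $e^{srZ_\theta}$ for the \emph{constant} angle $\theta=c/r^2$. It is therefore a diffeomorphism of that hypersurface. It follows that $\psi_s$ is bijective. Its differential is invertible on $\ker dx$ and preserves $dx$, so it is invertible. Thus $\psi_s$ is a diffeomorphism, for all $s$ and $r$.

\textbf{3. Estimates.} We have $\dist(\psi_s,\id)\leq r(\|A\|+\|B\|)$. The form $\psi_s^*\omega$ is the pull-back of $\omega_{sr}$ by the map $p\mapsto(p,x(p)/r^2)$, under which $d\theta$ becomes $dx/r^2$. By \eqref{eq:jet},
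\[
R_s=r\,\big(s\,a_{sr,\theta}+s^3\,b_{sr,\theta}\,dx\big)\Big|_{\theta=x/r^2}.
\]
The expression in parentheses is a smooth family of one-forms with support in a fixed compact set, and its parameters $(s,r,\theta)$ range in the compact set $[0,1]^2\times\Sph^1$. Hence $\|R_s\|\leq Cr$, with $C$ independent of $r$ and $s$.

If $Vx=0$, the function $x/r^2$ is constant along $V$, so $\Lie_V$ commutes with the substitution $\theta=x/r^2$. The same argument then gives $\|\Lie_VR_s\|\leq C'r$. It remains to take $r$ small.
\end{proof}

\begin{remark}
Step 1 is the only point of the paper where $n\geq2$ is needed. If $n=1$ then $H$ is a line field, and $d\omega|_H=0$.
\end{remark}

\begin{remark}
The derivatives of $\psi_1^*\omega$ across the level sets of $x$ are in general of order $1/r$. This does not prevent iteration, because the hypothesis $dx\wedge\omega\neq0$ involves no derivative of $\omega$, and the contact condition is preserved by any diffeomorphism.
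\end{remark}

\section{Density theorems}\label{sec:density}

\subsection{Density of isotopy classes}

The following statement contains Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:orbit}
Let $\omega$ be a contact form on $N$, with $n\geq2$. Let $\beta_t$, $t\in[0,1]$, be a homotopy of nowhere vanishing one-forms with $\beta_0=\omega$, constant outside a compact set $K$. For every neighbourhood $O$ of $K$ and every $\varepsilon>0$ there is an isotopy $\psi_t$, compactly supported in $O$, such that
\[
\dist(\psi_t,\id)<\varepsilon,\qquad\|\psi_t^*\omega-\beta_t\|<\varepsilon,\qquad\forall\,t\in[0,1].
\]
\end{theorem}

\begin{proof}
\textbf{1. A polygonal path.} Fix $\tau\in[0,1]$. At each point the cotangent space has a basis with no element proportional to $\beta_\tau$. So we can cover $K$ by finitely many balls $W_a$, with $\overline W_a\subset O$ and with coordinates $x_a^1,\dots,x_a^{2n+1}$ defined near $\overline W_a$, such that $dx_a^k\wedge\beta_\tau\neq0$ on $\overline W_a$ for all $k$. Choose $\delta_\tau\in(0,\varepsilon/3)$ such that the same holds with $\beta_\tau$ replaced by any $\gamma$ with $\|\gamma-\beta_\tau\|<\delta_\tau$.

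Let $\rho_a\in C_c^\infty(W_a)$ have sum $1$ on $K$. Expanding $\rho_a(\beta_{t'}-\beta_t)$ in coordinates we obtain
\[
\beta_{t'}-\beta_t=\sum_{a,k}h_{a,k}\,dx_a^k,\qquad h_{a,k}\in C^\infty_c(W_a).
\]
There is an interval $I_\tau\ni\tau$, open in $[0,1]$, such that for all $t,t'\in I_\tau$
\[
\|\beta_t-\beta_\tau\|+\sum_{a,k}\|h_{a,k}\,dx_a^k\|<\delta_\tau.
\]
Adding the terms one at a time, we join $\beta_t$ to $\beta_{t'}$ by a polygonal path. This path stays within $\delta_\tau$ of $\beta_\tau$, and hence within $2\varepsilon/3$ of $\beta_u$ for all $u\in I_\tau$.

Subdivide $[0,1]$ into intervals each contained in some $I_\tau$, and concatenate the corresponding paths. We obtain times $0=u_0<\dots<u_m=1$ and one-forms
\[
\gamma_0=\omega,\qquad\gamma_i=\gamma_{i-1}+h_i\,dx_i,\qquad i=1,\dots,m,
\]
with the following properties. The function $h_i$ is compactly supported in a ball $U_i$ with $\overline U_i\subset O$. The function $x_i$ is defined near $\overline U_i$, and $dx_i\wedge\gamma_{i-1}\neq0$ on $\overline U_i$. The segment $[\gamma_{i-1},\gamma_i]$ is within $2\varepsilon/3$ of $\beta_u$ for all $u\in[u_{i-1},u_i]$.

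With these data fixed, choose $\delta\in(0,\varepsilon/3)$ such that, for each $i$,
\begin{equation}\label{eq:margin}
\|\gamma-\gamma_{i-1}\|\leq\delta\quad\Longrightarrow\quad dx_i\wedge\gamma\neq0\ \text{ on }\overline U_i.
\end{equation}

\textbf{2. Following the path.} We construct contact forms $\omega^i$ with $\|\omega^i-\gamma_i\|\leq i\delta/m$, starting from $\omega^0:=\omega$. Given $\omega^{i-1}$, by \eqref{eq:margin} we can apply Proposition~\ref{prop:twist} to $\omega^{i-1},U_i,x_i,h_i$, with error $\delta/m$. The resulting isotopy $\psi^i_s$ satisfies
\[
\|(\psi_s^i)^*\omega^{i-1}-\gamma_{i-1}-s^2h_i\,dx_i\|\leq\frac{i\delta}{m},\qquad\forall\,s\in[0,1].
\]
We set $\omega^i:=(\psi_1^i)^*\omega^{i-1}$, which completes the induction.

Let $s_i:[u_{i-1},u_i]\to[0,1]$ be smooth, equal to $0$ near $u_{i-1}$ and to $1$ near $u_i$. Define
\[
\psi_u:=\psi_1^1\circ\dots\circ\psi_1^{i-1}\circ\psi^i_{s_i(u)},\qquad u\in[u_{i-1},u_i].
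\]
Then $\psi_u^*\omega=(\psi^i_{s_i(u)})^*\omega^{i-1}$ is within $\delta$ of the segment $[\gamma_{i-1},\gamma_i]$, and hence within $\varepsilon$ of $\beta_u$. By the triangle inequality, $\dist(\psi_u,\id)\leq\delta$.
\end{proof}

\subsection{A dense existence theorem}

For a one-form $\gamma$ and a vector field $V$ we write
\[
\|\gamma\|_V:=\|\gamma\|+\|\Lie_V\gamma\|.
\]
The following statement contains Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:dense}
Let $(\beta,\sigma)$ be an almost contact structure on $N$, with $n\geq2$, such that $\sigma=\Lev(\beta)$ outside a compact set. Let $V$ be a vector field with $\beta(V)=1$. For every $\varepsilon>0$ there is a contact form $\omega$, equal to $\beta$ outside a compact set, such that
\[
\omega(V)=1,\qquad\|\omega-\beta\|_V<\varepsilon,\qquad\Lev(\omega)\simeq\sigma\ \text{ on }TN/V.
\]
\end{theorem}

\begin{proof}
\textbf{1. Transversality to $V$.} By Theorem~\ref{thm:BEM} there are a contact form $\beta_0$ and a compactly supported homotopy $(\beta_t,\sigma_t)$ from $(\beta_0,\Lev(\beta_0))$ to $(\beta,\sigma)$. Apply Theorem~\ref{thm:orbit} to $\beta_t$, with a relatively compact $O$, and set $\beta'_t:=\psi_t^*\beta_0$. Outside $O$ we have $\beta_t'=\beta_t$. If the error is small enough, then $\beta'_t$ is nowhere a negative multiple of $\beta_t$, and $\beta_1'(V)>0$.

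Lemma~\ref{lem:track}, applied to $(\beta_t,\sigma_t)$ and $(\beta'_t,\Lev(\beta'_t))$, gives $\Lev(\beta'_1)\simeq\sigma$. Therefore the contact form $\omega^0:=\beta_1'/\beta_1'(V)$ equals $\beta$ outside a compact set, and satisfies $\omega^0(V)=1$ and $\Lev(\omega^0)\simeq\sigma$.

\textbf{2. The derivative along $V$.} The form $\beta-\omega^0$ has compact support and vanishes on $V$. Using flow boxes of $V$ and a partition of unity, we write
\[
\beta-\omega^0=\sum_{i=1}^mh_i\,dx_i,
\]
where $h_i$ is compactly supported in a ball $U_i$, and $dx_i\neq0$ and $Vx_i=0$ on $U_i$. Note that $dx_i\wedge\gamma\neq0$ on $U_i$ for \emph{every} one-form $\gamma$ with $\gamma(V)>0$. Let $Q:=\bigcup_i\overline U_i$, and let $\delta>0$ satisfy $\delta\max_Q|V|<1/2$.

We apply Proposition~\ref{prop:twist} successively to the terms $h_i\,dx_i$, each time with error $\delta/m$ in the norm $\|\cdot\|_V$. The added terms vanish on $V$, and the accumulated error is supported in $Q$ and is less than $\delta$. So all the contact forms met along the way are positive on $V$, and each application is legitimate. We end with a contact form $\omega'$, equal to $\beta$ outside $Q$, with $\|\omega'-\beta\|_V<\delta$. It is joined to $\omega^0$ by a compactly supported homotopy of contact forms positive on $V$. Hence $\Lev(\omega')\simeq\sigma$.

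Finally, let $f:=\omega'(V)$ and $\omega:=\omega'/f$. We have
\[
f-1=(\omega'-\beta)(V),\qquad Vf=\big(\Lie_V(\omega'-\beta)\big)(V).
\]
Both functions are $O(\delta)$ and vanish outside $Q$. Thus $\|\omega-\beta\|_V\leq C\delta$, where $C$ depends only on $\beta$, $V$ and $Q$. We conclude by taking $\delta$ small.
\end{proof}

\subsection{Consequences}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
$(i)$ Sufficiently close hyperplane fields are homotopic, and isomorphic as vector bundles. This proves that both conditions are necessary. It also allows us to assume that the given field is smooth, equal to $\ker\beta$. The first condition is then sufficient by Theorem~\ref{thm:dense}, applied with any $V$ such that $\beta(V)=1$. The second one is sufficient by Theorem~\ref{thm:orbit}.

$(ii)$ A contact structure transverse to $V$ is isomorphic to $TM/V$. For the converse, apply Theorem~\ref{thm:dense} to any $\beta$ with $\beta(V)=1$.

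$(iii)$ Let $F_t:T\Sigma\to TM|_\Sigma$ be the given homotopy. By the homotopy lifting property there are automorphisms $G_t$ of $TM|_\Sigma$ with $G_0=\id$ and $G_t|_{T\Sigma}=F_t$. Cutting off the parameter $t$ in a tubular neighbourhood, we extend them to automorphisms of $TM$ with $G_0=\id$. Let $\xi=\ker\omega$ and $\beta_t:=\omega\circ G_t$. The restriction of $\beta_1$ to $T\Sigma$ is $\omega\circ F_1$, which vanishes nowhere. If $\psi_t$ is given by Theorem~\ref{thm:orbit} with $\varepsilon$ small, the same is true of $\psi_1^*\omega$. Hence $\psi_1(\Sigma)$ is transverse to $\xi$.
\end{proof}

\begin{remark}[Sharpness]
Theorems~\ref{thm:B} and~\ref{thm:C} cannot hold in the $C^1$ topology. Indeed, if $\beta$ is a $C^1$-limit of contact forms on a connected manifold, then $\beta\wedge(d\beta)^n$ does not change sign.
\end{remark}

\section{Approximation of foliations}\label{sec:fol}

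Theorem~\ref{thm:dense} controls the derivative across the leaves of a foliation, but not the derivatives along them. Compressing the transverse coordinate makes the latter small and leaves the former unchanged. We first illustrate this on products.

\begin{example}[Product foliations]\label{ex:product}
Let $\Sigma$ be a closed almost complex manifold of dimension $2n\geq4$, and let $\eta>0$. Theorem~\ref{thm:dense} gives a contact form $dt+\mu(y,t)$ on $\Sigma\times\R/\Z$ with $\|\partial_t\mu\|<\eta$. Pulling back by the covering $t=kz$ and dividing by $k$, we obtain the contact form $dz+\frac1k\mu(y,kz)$. Its $C^1$ distance from $dz$ is at most $\eta+O(1/k)$.
\end{example}

A general foliation has no global transverse coordinate. We will carry out the compression in finitely many disjoint open sets, each contained in a foliation chart, and use a linear deformation elsewhere.

\subsection{Filling a foliation chart}

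In this subsection $(y,z)\in\R^{2n}\times\R$, with $n\geq2$, and all norms are Euclidean. For $X\subset\R^{2n}\times\R$ we set $X_z:=\{y\mid(y,z)\in X\}$. The symbols $\lambda,\mu,\nu$ denote families of one-forms in the variable $y$, and $\sigma,\Theta$ denote families of two-forms in $y$.

\begin{prop}\label{prop:fill}
Let $U\subset\R^{2n}\times\R$ be open and let $K\subset U$ be compact. Let $\lambda=\lambda_z(y)$ and $\sigma=\sigma_z(y)$ be defined on $U$, with $\sigma$ non-degenerate and $\sigma=d_y\lambda$ on $U\setminus K$. For every $\eta>0$ there are a compact set $K'\subset U$, containing $K$ in its interior, and a constant $C$ with the following property. For all small $\varepsilon>0$ there is a family $\mu^\varepsilon(y,z)$, supported in the interior of $K'$, such that
\begin{equation}\label{eq:bounds}
\|\mu^\varepsilon\|+\|\partial_y\mu^\varepsilon\|\leq C,\qquad\|\partial_z\mu^\varepsilon\|\leq\frac{3\eta}{\varepsilon},
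\end{equation}
and $dz+\varepsilon(\lambda+\mu^\varepsilon)$ is contact at every point of $K'$.
\end{prop}

\begin{proof}
We introduce a fast variable $t$, which will be set equal to $z/\varepsilon$ at the end. For a family $\mu(y,t)$ and a \emph{fixed} value of $z$, let
\[
L_z[\mu]:=d_y(\lambda_z+\mu)-(\lambda_z+\mu)\wedge\partial_t\mu.
\]
By \eqref{eq:graph} this is the Levi form of $dt+\lambda_z+\mu$ on $U_z\times\R$.

\textbf{1. Periodic patterns.} A \emph{pattern} is a triple $(S,\mu,\Theta)$ of the following kind. The set $S\subset\R^{2n}$ is compact. The families $\mu(y,t)$ and $\Theta_s(y,t)$, $s\in[0,1]$, are $1$-periodic in $t$, vanish for $y\notin S$, and satisfy
\[
\|\mu\|+\|\partial_t\mu\|<\eta,\qquad\Theta_0=\Theta_1=0.
\]
We say that the pattern is \emph{valid at $z$} if $S\subset U_z$ and the two-form
\begin{equation}\label{eq:valid}
H_{z,s}:=(1-s)\,\sigma_z+s\,L_z[\mu]+\Theta_s
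\end{equation}
is non-degenerate on $U_z\times\R$ for all $s\in[0,1]$. Note that $H_{z,0}=\sigma_z$, that $H_{z,1}=L_z[\mu]$, and that $H_{z,s}=\sigma_z$ for $y\notin S\cup K_z$.

For every $z$ there is a pattern valid at $z$. If $K_z=\emptyset$, the zero pattern, with $S=\emptyset$, is valid. Otherwise we apply Theorem~\ref{thm:dense} on $U_z\times\R/\Z$ to the almost contact structure $(dt+\lambda_z,\sigma_z)$, with $V=\partial_t$ and error $\eta$. It yields a contact form $dt+\lambda_z+\mu$ and a compactly supported homotopy of non-degenerate forms from $\sigma_z$ to $L_z[\mu]$. We take this homotopy as $H_{z,s}$ and define $\Theta_s$ by \eqref{eq:valid}.

A pattern valid at $z$ is valid at all nearby $z'$. Indeed, let $\hat S\subset U_z$ be a compact neighbourhood of $S\cup K_z$. For $z'$ near $z$ we have $K_{z'}\subset\hat S\subset U_{z'}$. The form $H_{z',s}$ is non-degenerate for $y\in\hat S$ by continuity and periodicity, and it equals $\sigma_{z'}$ for $y\notin\hat S$.

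Since $K$ is compact, we can now find $z_0<\dots<z_l$ and patterns $(S_j,\mu_j,\Theta^j)$, for $j=0,\dots,l+1$, such that the $j$-th pattern is valid at every point of $I_j$. Here
\[
I_0:=(-\infty,z_0],\qquad I_j:=[z_{j-1},z_j]\quad(1\leq j\leq l),\qquad I_{l+1}:=[z_l,+\infty),
\]
and the first and last patterns are zero.

\textbf{2. Transitions.} Fix $j\in\{0,\dots,l\}$. The patterns of index $j$ and $j+1$ are both valid at $z_j$. Let $H^-_s$ and $H^+_s$ be the corresponding homotopies \eqref{eq:valid} at $z=z_j$. Choose $\kappa:\R\to[0,1]$ with $\kappa=0$ on $(-\infty,1]$, $\kappa=1$ on $[2,+\infty)$, and $|\kappa'|\leq2$. On $U_{z_j}\times\R$ define
\[
\bar\mu:=\kappa(-t)\,\mu_j+\kappa(t)\,\mu_{j+1},\qquad
\bar\sigma:=\begin{cases}H^-_{\kappa(-t)}&t\leq0,\\ H^+_{\kappa(t)}&t\geq0.\end{cases}
\]
Then $\|\partial_t\bar\mu\|\leq2\eta$. The form $\bar\sigma$ is smooth and non-degenerate. It equals $L_{z_j}[\bar\mu]$ outside the compact set $(S_j\cup S_{j+1}\cup K_{z_j})\times[-2,2]$.

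Apply Theorem~\ref{thm:dense} on $U_{z_j}\times\R$ to $(dt+\lambda_{z_j}+\bar\mu,\bar\sigma)$, with $V=\partial_t$ and error $\eta$. We obtain a family $\nu_j(y,t)$, a compact set $S_j'\subset U_{z_j}$ and a number $T\geq2$ such that $L_{z_j}[\nu_j]$ is non-degenerate, $\|\partial_t\nu_j\|\leq3\eta$, and
\[
\nu_j=0\ \text{ for }y\notin S'_j,\qquad\nu_j=\mu_j\ \text{ for }t\leq-T,\qquad\nu_j=\mu_{j+1}\ \text{ for }t\geq T.
\]
We take the same $T$ for all $j$. Let $K'\subset U$ be a compact set whose interior contains $K$ and all the compact sets $S_j\times I_j$ and $S_j'\times\{z_j\}$. None of the choices made so far depends on $\varepsilon$.

\textbf{3. Assembly.} Let $k_j:=\lfloor z_j/\varepsilon\rfloor$ for $0\leq j\leq l$, and set $k_{-1}:=-\infty$ and $k_{l+1}:=+\infty$. For small $\varepsilon$ we have $k_j-k_{j-1}>2T+2$. Define
\[
m^\varepsilon(y,t):=\begin{cases}
\mu_j(y,t)&\text{if }k_{j-1}+T<t<k_j-T,\\
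\nu_j(y,t-k_j)&\text{if }|t-k_j|<T+1.
\end{cases}
\]
The two formulas agree on the overlaps, because the $\mu_j$ are $1$-periodic and the $k_j$ are integers. We set $\mu^\varepsilon(y,z):=m^\varepsilon(y,z/\varepsilon)$.

In the first case of the definition $z=\varepsilon t$ belongs to $I_j$, and in the second case $|z-z_j|\leq(T+2)\varepsilon$. So $\mu^\varepsilon$ is supported in the interior of $K'$ for small $\varepsilon$. The families $\mu_j$ and $\nu_j$ are finite in number and have bounded derivatives, and their $t$-derivatives are bounded by $3\eta$. This gives \eqref{eq:bounds}.

\textbf{4. The contact condition.} By \eqref{eq:graph}, at a point $(y,z)\in K'$ we have
\begin{equation}\label{eq:levieps}
\frac1\varepsilon\Lev\big(dz+\varepsilon(\lambda+\mu^\varepsilon)\big)=L_z[m^\varepsilon](y,z/\varepsilon)-\varepsilon\,(\lambda+\mu^\varepsilon)\wedge\partial_z\lambda.
\end{equation}
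The last term is $O(\varepsilon)$, uniformly on $K'$. For $\delta>0$ consider the compact sets of two-forms
\begin{gather*}
\big\{L_z[\mu_j](y,t)\ \big|\ (y,z)\in K',\ z\in I_j,\ t\in[0,1]\big\},\\
\big\{L_z[\nu_j](y,t)\ \big|\ (y,z)\in K',\ |z-z_j|\leq\delta,\ |t|\leq T+1\big\}.
\end{gather*}
Those in the first line consist of non-degenerate forms by Step 1. By Step 2 and compactness, so do those in the second line, once $\delta$ is fixed small enough. If $(T+2)\varepsilon\leq\delta$, the first term on the right hand side of \eqref{eq:levieps} lies in the union of these sets, which does not depend on $\varepsilon$. Hence \eqref{eq:levieps} is non-degenerate on $K'$ for all small $\varepsilon$.
\end{proof}

\subsection{The approximation theorem}

We can now prove Theorem~\ref{thm:A}. We state it in terms of defining forms.

\begin{theorem}\label{thm:fol}
Let $M$ be a closed oriented manifold of dimension $2n+1\geq5$. Let $\beta$ be a nowhere vanishing one-form with $\beta\wedge d\beta=0$, defining the foliation $\mathcal F$. The following are equivalent:
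\begin{enumerate}[label=$(\roman*)$]
\item $T\mathcal F$ admits a symplectic structure $\sigma$ with $\beta\wedge\sigma^n>0$;
\item $\beta$ is a $C^0$-limit of positive contact forms;
\item $\beta$ is a $C^1$-limit of positive contact forms.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $M$ is connected. Fix a vector field $V$ with $\beta(V)=1$. Clearly $(iii)$ implies $(ii)$. If $\omega$ is a positive contact form with $\omega(V)>0$, then $\Lev(\omega)$ is a symplectic structure on $TM/V\cong T\mathcal F$ with the required orientation. So $(ii)$ implies $(i)$. We now assume $(i)$ and prove $(iii)$.

\textbf{1. Charts.} Near each point, take a first integral $z$ of $\mathcal F$ with $Vz>0$, and independent first integrals $y=(y_1,\dots,y_{2n})$ of $V$. They form a chart in which $\beta=e^u\,dz$ for some function $u$. Fix a finite cover of $M$ by such charts, each relatively compact in a larger one.

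We identify sections $\lambda$ of $T^*\mathcal F$ with one-forms vanishing on $V$. In the charts these are families of one-forms in $y$. Set
\[
D\lambda:=e^u\,d_y(e^{-u}\lambda).
\]
Under a change of chart, $u$ changes locally by a function of $z$. Hence $D\lambda$ is a globally defined section of $\Lambda^2T^*\mathcal F$. By \eqref{eq:graph}, for fixed $\lambda$ we have
\begin{equation}\label{eq:linear}
\Lev(\beta+\varepsilon\lambda)=\varepsilon\,D\lambda+O(\varepsilon^2).
\end{equation}

\textbf{2. Reduction to disjoint holes.} The operator $D$ has order one, and it has the same symbol as the leafwise differential. So it defines a surjective linear map from the $1$-jet bundle of $T^*\mathcal F$ to $\Lambda^2T^*\mathcal F$. Choose a section $F$ of the jet bundle which is mapped to $\sigma$.

Apply Theorem~\ref{thm:HAT} to $F$ and to the $2n$-skeleton $P$ of a fine triangulation of $M$, with $\delta$ small. The set $M\setminus\varphi(P)$ is the disjoint union of the images $U_1,\dots,U_q$ of the open top-dimensional simplices, and each $U_i$ is contained in one of our charts. We also obtain a section $\lambda$ on a neighbourhood of $\varphi(P)$, where all convex combinations of $D\lambda$ and $\sigma$ are non-degenerate.

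Let $\chi:M\to[0,1]$ be supported in that neighbourhood and equal to $1$ near $\varphi(P)$. Replace the pair $(\lambda,\sigma)$ by $(\chi\lambda,\ \chi D\lambda+(1-\chi)\sigma)$. Now $\lambda$ and $\sigma$ are globally defined, $\beta\wedge\sigma^n>0$, and $D\lambda=\sigma$ on an open neighbourhood $O$ of $\varphi(P)$. The sets $K_i:=U_i\setminus O$ are compact.

\textbf{3. Filling the holes.} Fix $\eta>0$. In the chart containing $U_i$, apply Proposition~\ref{prop:fill} to $U_i$, $K_i$, $e^{-u}\lambda$ and $e^{-u}\sigma$. Let $K_i'$ and $\mu_i^\varepsilon$ be the resulting set and family. Define
\[
\omega^\varepsilon:=\begin{cases}
\beta+\varepsilon\lambda+\varepsilon\,e^u\mu_i^\varepsilon&\text{on }U_i,\\
\beta+\varepsilon\lambda&\text{on }M\setminus\bigcup_iK_i'.
\end{cases}
\]
This is a smooth one-form on $M$. On $U_i$ it equals $e^u\big(dz+\varepsilon(e^{-u}\lambda+\mu^\varepsilon_i)\big)$, so it is contact on $K'_i$ for small $\varepsilon$.

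The complement of the interiors of the sets $K'_i$ is a non-empty compact subset of $O$. There $\omega^\varepsilon=\beta+\varepsilon\lambda$, which by \eqref{eq:linear} is a positive contact form for small $\varepsilon>0$. Thus $\omega^\varepsilon$ is contact on all of $M$, and it is positive because $M$ is connected.

Finally, \eqref{eq:bounds} gives
\[
\|\omega^\varepsilon-\beta\|_{C^1}\leq C_0\,\eta+C_\eta\,\varepsilon,
\]
where $C_0$ depends only on $\beta$, the metric and the charts, and $C_\eta$ does not depend on $\varepsilon$. Choosing first $\eta$ and then $\varepsilon$ sufficiently small, we obtain $(iii)$.
\end{proof}

\end{document}
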